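# Reflection Trees: Learning Reversible Hidden Markov Models in Quasi-Polynomial Time using Recursive Inverse Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hidden Markov models are a standard description of sequential data. However, the efficient algorithms that learn them from ordinary samples rely on rank or observability conditions, and the unrestricted problem contains noisy parity. Many physical applications supply a different kind of structure, namely detailed balance. We prove that this alone removes the exponential barrier. The law of $L$ consecutive observations from any stationary reversible hidden Markov model with $k$ states and $n$ symbols can be learned to total variation error $\varepsilon$ with $\mathrm{poly}(n,1/\varepsilon)\,k^{O(\log L)}$ samples and operations. No rank, observability, separation, minimum weight or mixing condition is needed. The estimator performs inverse regression on the unseen state at every node of a binary tree of time intervals. As applications, we obtain a next-symbol predictor in time $\mathrm{poly}(n)\,k^{O(\log\log k)}$ at constant accuracy, and we learn arbitrary low-rank sequence models from passively collected pairs of completions.

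## 1 Introduction

Hidden Markov models (HMMs) explain a dependent sequence through a small unobserved state. When that state describes a physical system in equilibrium, its dynamics are reversible. Reversible HMMs are therefore basic models for ion channel recordings (Fredkin and Rice, 1986) and molecular kinetics (Noé et al., 2013). They also include mixtures of i.i.d. sources (Rabani et al., 2014) and mixtures of stationary reversible Markov chains. In such applications, many states may produce the same signal.

A long line of work asks which HMMs can be learned efficiently. Mossel and Roch (2006) showed that the general problem is at least as hard as noisy parity. Positive results assume full-rank parameters (Mossel and Roch, 2006; Hsu et al., 2012), generic or smoothed parameters (Huang et al., 2016; Bhaskara et al., 2019), or sparse and well-conditioned transitions (Sharan et al., 2017). Another line gives the learner more power. Kakade et al. (2023) and Liu and Moitra (2025) query conditional distributions given chosen prefixes, and the latter learn every HMM in polynomial time this way. For worst-case reversible models and ordinary samples, we know of no earlier algorithm that avoids time exponential in either the sequence length or the number of states.

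In this work, we develop *reflection trees*, which learn every stationary reversible HMM in quasi-polynomial time. The design resembles the dimension reduction forests of Loyal et al. (2021). They repeat inverse regression inside the nodes of a tree, and observe that the conditions justifying it pass from a parent to its children. Their nodes are regions of a covariate space, while ours are intervals of time, with the hidden state as the response. Their theorems do not apply here, so we prove the corresponding inheritance property directly. We first explain the two obstacles that the construction has to overcome.

## 2 Motivation

Let $(H_t)$ be a stationary Markov chain on at most $k$ states, where $k\ge2$ is known. Its transition matrix $P$ and stationary law $\pi$ satisfy
$$\pi_hP(h,h')=\pi_{h'}P(h',h).$$
The chain may be reducible or periodic. Given the chain, the observations $X_t$ are independent, and $X_t$ has law $O(\cdot\mid H_t)$ on an alphabet $\Sigma$ of size $n$. We see independent copies of $X_{1:L}=(X_1,\dots,X_L)$ and wish to estimate their law $p$.

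### 2.1 Inverse Regression without the Response

Sliced inverse regression (Li, 1991) reduces a feature vector $\psi$ using the second moment matrix of its conditional mean given the response. Take $\psi$ to be a function of $X_{1:T}$ and put $\bar\psi=\mathbb E[\psi\mid H_0]$. The response $H_0$ is never seen. However, given $H_0$, the reversed past is an independent copy of the future. Hence
$$\mathbb E\big[\psi(X_1,\dots,X_T)\,\psi(X_{-1},\dots,X_{-T})^{\rm T}\big]=\mathbb E\big[\bar\psi\bar\psi^{\rm T}\big].\tag{2.1}$$
This is reflection positivity (Fröhlich et al., 1978), and related identities underlie variational methods in molecular kinetics (Noé and Nüske, 2013). The right side is positive semidefinite, so information about the state cannot cancel.

As an illustration, fix a secret $s\in\{0,1\}^m$ with $m$ even. Form a graph on the vertices $(j,b)$, where $0\le j\le m$ and $b\in\{0,1\}$. For each bit $x$, join $(j-1,b)$ to $(j,b\oplus s_jx)$ through a new midpoint that displays $(j,x)$. A vertex $(j,b)$ displays $j$. It also displays $b$ if $j=0$, and a noisy copy of $b$ if $j=m$.

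A walk that only moves to the right produces noisy parity examples. The simple random walk, which is reversible, is still highly degenerate: the states $(m/2,0)$ and $(m/2,1)$ look identical for $m-1$ steps. Yet its excursions from level $0$ can turn back at any level, and these reveal $s$ one coordinate at a time. Identity (2.1) is the general form of this effect.

### 2.2 The Accumulation of Error

It is natural to prepend one symbol to a $k$-dimensional statistic, reduce the result to dimension $k$ by (2.1), and repeat. Such iterated projections were developed for static mixtures by Liu and Li (2022) and Diakonikolas and Kane (2025), and were recently applied to self-selection by Zhou (2026).

For an HMM, the statistic must also be rescaled, because the probabilities of words vary exponentially. Our rescaling step multiplies the existing error by a factor of order $k$, so a sequential scheme would lose $k^{O(T)}$. Kakade et al. (2023) control a similar accumulation through a spectral condition called fidelity. Liu and Moitra (2025) control it through relative entropy projections computed from conditional queries.

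We have neither tool, so we use a tree. The later half of an interval is reduced first. Its statistic is then passed to the earlier half *as an observation*. However imperfect that statistic is, it is an actual function of the data, so the earlier half faces an exact problem of the same type. Each error is then amplified only by its $O(\log T)$ ancestors.

## 3 Reflection Trees

We describe the splitting rule in Section 3.1, the reduction inside a node in Section 3.2, and the resulting density estimate in Section 3.3.

The construction applies to any sequence $X_{1:T}$ accompanied by finitely valued states $S_0,\dots,S_T$. A *twin sample at time $t$* is a pair $(Y,Y')$ obtained by drawing $S_t$ and then drawing two conditionally independent copies of $X_{t+1:T}$. The state is not revealed. For a reversible HMM, we take $S_t=H_t$. By stationarity and reversibility, reading $T-t$ symbols outward in each direction from the center of a window of length $2T+1$ gives a twin sample at time $t$.

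We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|Z\|_2=(\mathbb E|Z|^2)^{1/2}$. For a function $f$ of $X_{t+1:T}$, we write $\bar f=\mathbb E[f\mid S_t]$.

### 3.1 The Splitting Rule

A *statistic at time $t$* is a function $\chi:\Sigma^{T-t}\to\mathbb R^m$ with $|\chi|\le1$. A node of the tree is an interval $(s,t]$ together with such a statistic. Its target is
$$\mu_\chi(v)=\mathbb E\big[\mathbb 1\{X_{s+1:t}=v\}\,\chi(X_{t+1:T})\mid S_s\big],\qquad v\in\Sigma^{t-s}.$$
The root is $(0,T]$ with $\chi\equiv1$, so its target is the conditional law of the whole sequence given $S_0$.

A *reduction* of $\chi$ over $(s,t]$ is a pair $(\psi,F)$. Here $\psi$ is a statistic at time $s$ with values in $\mathbb R^r$, and $F:\Sigma^{t-s}\to\mathbb R^{m\times r}$ is a decoder. We call $r$ the dimension. With $\|Fy\|_1=\sum_v|F(v)y|$, define
$$\mathrm{gain}=\sup_{|y|\le1}\|Fy\|_1,\qquad \mathrm{error}=\Big\|\sum_v\big|\mu_\chi(v)-F(v)\bar\psi\big|\Big\|_2 .$$
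For a target accuracy $\delta\in(0,1)$, set
$$J=\lceil\log_2T\rceil,\qquad \delta_j=\delta\,(100k^2)^{j-J},\qquad B=\max\{\sqrt n,\,4k^2\}.$$

> **Algorithm 1: Reflection tree.** To compute $\mathrm{Tree}(s,t,\chi)$:
>
> 1. If $t=s+1$, set $\psi(cx)=\mathbf e_c\otimes\chi(x)$ and $F(c)=\mathbf e_c^{\rm T}\otimes I_m$ for $c\in\Sigma$.
> 2. Otherwise, let $u=\lfloor(s+t)/2\rfloor$. Compute $(\psi_1,F_1)=\mathrm{Tree}(u,t,\chi)$ and then $(\psi,F_2)=\mathrm{Tree}(s,u,\psi_1)$. Set $F(vv')=F_1(v')F_2(v)$ for $v\in\Sigma^{u-s}$ and $v'\in\Sigma^{t-u}$.
> 3. Return the output of Algorithm 2 on $(\chi,\psi,F)$ with $\eta=\delta_j/(35k)$, where $j=\lceil\log_2(t-s)\rceil$.

### 3.2 Local Inverse Regression

Composing two reductions multiplies their gains, so each node must bring the gain back down. It first removes the directions of $\psi$ that carry little information about the state. It then replaces $\psi$ by bounded features adapted to the decoder, chosen by the exchange argument for barycentric spanners (Awerbuch and Kleinberg, 2008). The exchange involves sums over exponentially many words, which we estimate from twin samples.

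> **Algorithm 2: Local reduction.** Given $(\chi,\psi,F)$ on $(s,t]$ and $\eta\in(0,1]$, put $\theta=\eta^2/(2kB^2)$. Every average below uses fresh twin samples at time $s$.
>
> 1. Let $\hat C$ be the symmetrized average of $\psi(Y)\psi(Y')^{\rm T}$. Let the diagonal matrix $\Lambda$ hold its $d$ eigenvalues that exceed $\theta$, and let $U$ hold the corresponding orthonormal eigenvectors. If $d=0$, return the zero statistic and zero decoder. Otherwise, set
> $$z=\Lambda^{-1/2}U^{\rm T}\psi,\qquad D(v)=F(v)U\Lambda^{1/2}.$$
> 2. For nonzero $y\in\mathbb R^d$, define, with $0/0=0$,
> $$G_y(v)=\frac{D(v)y}{|D(v)y|},\qquad \phi_y(vx)=G_y(v)^{\rm T}\chi(x).$$
> To *test* $y$, compute the average $\hat M_y$ of $\phi_y(Y)z(Y')$ and put $a(y)=\hat M_y+5\eta\,y/|y|$.
> 3. Initialize $(a_i,f_i)=(\eta\mathbf e_i,0)$ for $1\le i\le d$.
> 4. Let $y_1,\dots,y_d$ be the basis with $a_i^{\rm T}y_j=\mathbb 1\{i=j\}$, and test each $y_i$. If $a(y_i)^{\rm T}y_i>2$ for some $i$, replace one such pair $(a_i,f_i)$ by $(a(y_i),\phi_{y_i})$ and repeat this step.
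> 5. Return $\psi'=d^{-1/2}(f_1,\dots,f_d)^{\rm T}$ and $F'(v)=d^{1/2}D(v)[y_1,\dots,y_d]$.

### 3.3 The Density Estimate

For $L\ge3$, write $L=2T+\ell$ with $\ell\in\{1,2\}$. Split the window into its reversed first part $V=(X_T,\dots,X_1)$, its middle $Z=X_{T+1:T+\ell}$, and its last part $V'=X_{T+\ell+1:L}$.

Let $(\psi,F)=\mathrm{Tree}(0,T,1)$. For $c\in\Sigma^\ell$, let $\hat N_c$ be the average of $\mathbb 1\{Z=c\}\psi(V)\psi(V')^{\rm T}$ over fresh windows. In the coordinates $(V,Z,V')$, our first estimate is
$$\tilde p(v,c,v')=F(v)\hat N_cF(v')^{\rm T}.\tag{3.1}$$
This function can be negative. Returning to the original order of symbols, let $\tilde p(u)$ denote its sum over all words with prefix $u$. The final estimate $\hat p$ generates symbols from left to right by
$$\hat p(c\mid u)=\frac{\tilde p(uc)_+}{\sum_{c'\in\Sigma}\tilde p(uc')_+},\qquad c\in\Sigma,\tag{3.2}$$
using the uniform law when the denominator is zero.

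## 4 Theoretical Results

We now show that the conditions needed at the root suffice at every node, and we deduce the learning guarantee. Proofs are in Section S.3 of the Supplementary Material. Running times count real arithmetic operations, including square roots and random draws, with cubic cost for a symmetric eigendecomposition.

**Assumption 1 (Sufficiency).** For every $t$, the suffix $X_{t+1:T}$ is independent of $(S_0,\dots,S_{t-1},X_{1:t})$ given $S_t$.

**Assumption 2 (Low Rank).** For every $t$, the conditional laws of $X_{t+1:T}$ given the values of $S_t$ span a space of dimension at most $k$.

Both hold for an HMM with $S_t=H_t$. Reversibility is used to obtain twin samples and to join the two halves in (3.1).

**Theorem 4.1.** *Suppose Assumptions 1 and 2 hold.*

*(a) For any vector-valued functions $f,g$ of $X_{t+1:T}$, a twin sample at time $t$ satisfies $\mathbb E[f(Y)g(Y')^{\rm T}]=\mathbb E[\bar f\bar g^{\rm T}]$. This matrix has rank at most $k$.*

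*(b) Let $(\psi_1,F_1)$ reduce $\chi$ over $(u,t]$ with gain $g_1$ and error $\eta_1$. Let $(\psi_2,F_2)$ reduce $\psi_1$ over $(s,u]$ with gain $g_2$ and error $\eta_2$. Then $\psi_2$ and $F(vv')=F_1(v')F_2(v)$ reduce $\chi$ over $(s,t]$ with gain at most $g_1g_2$ and error at most $\eta_1+g_1\eta_2$.*

Part (a) places no accuracy requirement on $f$ or $g$. This is why inverse regression remains valid in a node whose input was itself estimated.

Call a run of Algorithm 2 *accurate* if $\hat C$ is within $\theta\eta/B$ of its expectation in operator norm and each $\hat M_y$ is within $\eta$ of its expectation.

**Theorem 4.2.** *Suppose Assumptions 1 and 2 hold, and $(\psi,F)$ reduces $\chi$ with gain at most $B$ and error at most $\eta$. An accurate run of Algorithm 2 makes at most $k\log_2(11B/\eta)$ replacements. It returns a reduction of $\chi$ with dimension at most $k$, gain at most $2k$, and error at most $35k\eta$.*

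The new gain does not depend on $B$, and the new error is linear in $\eta$. These two facts allow the step to be repeated up the tree.

**Theorem 4.3.** *Suppose Assumptions 1 and 2 hold, and let $\delta,\beta\in(0,1)$. With probability at least $1-\beta$, $\mathrm{Tree}(0,T,1)$ returns a reduction with dimension at most $k$, gain at most $2k$, and*
$$\Big\|\sum_{v\in\Sigma^T}\big|\mathbb P(X_{1:T}=v\mid S_0)-F(v)\bar\psi\big|\Big\|_2\le\delta .$$
*It uses $\mathrm{poly}(n,1/\delta)\,k^{O(\log 2T)}\log(2/\beta)$ twin samples and operations.*

Our main result follows.

**Theorem 4.4.** *Let $p$ be the law of $L\ge3$ consecutive observations from a stationary reversible HMM with at most $k$ states and $n$ symbols. For $\varepsilon,\beta\in(0,1)$, the estimate (3.2) with $\delta=\varepsilon/(4L)$ satisfies $d_{\rm TV}(\hat p,p)\le\varepsilon$ with probability at least $1-\beta$. It is computed from*
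$$\mathrm{poly}(n,1/\varepsilon)\,k^{O(\log L)}\log(2/\beta)$$
*independent samples of $p$ and as many operations. Once computed, $\hat p$ can be sampled and evaluated in time $\mathrm{poly}(k,n,L)$.*

All implied constants are absolute. In particular, the bound does not involve $\min_h\pi_h$ or any singular value of the model.

## 5 Applications

We give three consequences, each with success probability at least $0.9$ and with $\varepsilon\le1/2$. Proofs are in Section S.4.

### 5.1 Prediction from an Infinite Past

Sharan et al. (2018) showed that a window of $O(\varepsilon^{-2}\log k)$ symbols suffices to predict any HMM to average total variation error $\varepsilon$. Learning the predictor by counting costs $n^{O(\varepsilon^{-2}\log k)}$. They also gave evidence that a cost exponential in the window length is unavoidable for general HMMs. For reversible models it can be avoided.

**Corollary 5.1.** *Let $L=\lceil2\varepsilon^{-2}\log k\rceil$. From independent windows of length $L$ of a stationary reversible HMM, one can compute in time $\mathrm{poly}(n,1/\varepsilon)\,k^{O(\log(\varepsilon^{-1}\log 2k))}$ a predictor satisfying*
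$$\mathbb E\,d_{\rm TV}\big(\hat p(\cdot\mid X_{1:L-1}),\ \mathbb P(X_L\in\cdot\mid X_{-\infty:L-1})\big)\le\varepsilon .$$

### 5.2 A Single Trajectory

Recordings often consist of one long sequence. Some mixing is then necessary, but it enters the cost only linearly.

**Corollary 5.2.** *Suppose $P$ has absolute spectral gap at least a known $\gamma>0$. Then the guarantee of Theorem 4.4 can be obtained from one stationary trajectory of length $\gamma^{-1}\mathrm{poly}(n,1/\varepsilon)\,k^{O(\log L)}$.*

### 5.3 Paired Completions

Twin samples also arise when a prefix is completed twice. Say that a law $p$ on $\Sigma^T$ has *rank at most $k$* if, at each time, the conditional laws of the suffix given the prefix span at most $k$ dimensions. This includes all $k$-state HMMs, even nonreversible and time-inhomogeneous ones.

**Corollary 5.3.** *Suppose that, for each $0\le t<T$, we receive independent records consisting of a length-$t$ prefix drawn from $p$ and two conditionally independent completions. Then any $p$ of rank at most $k$ can be learned to total variation error $\varepsilon$ with $\mathrm{poly}(n,1/\varepsilon)\,k^{O(\log 2T)}$ records and operations.*

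The algorithm of Liu and Moitra (2025) is faster, but it chooses its prefixes adaptively. Here the data can be collected before learning begins.

## 6 Discussion

We have shown that detailed balance, with no further condition, makes hidden Markov models learnable in quasi-polynomial time. Reflection makes the inverse regression matrix of the hidden state observable. Recursion on a tree limits each error to logarithmically many amplifications.

The result has two limitations. First, the bound is quasi-polynomial, and we do not know whether polynomial time is possible. The exponent comes from the factors of $k$ in Theorem 4.2, and replacing them by constants would give a polynomial algorithm. Second, the estimate is a sequential model built from matrix products, and need not itself be a $k$-state HMM. We do not recover $P$ and $O$, which are not identifiable in this generality. The constants have not been optimized, and we report no numerical experiments.

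## References

Awerbuch, B. and Kleinberg, R. (2008). Online linear optimization and adaptive routing. *J. Comput. Syst. Sci.*

Bhaskara, A., Chen, A., Perreault, A. and Vijayaraghavan, A. (2019). Smoothed analysis in unsupervised learning via decoupling. *FOCS*.

Diakonikolas, I. and Kane, D. M. (2025). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

Fredkin, D. R. and Rice, J. A. (1986). On aggregated Markov processes. *J. Appl. Probab.*

Fröhlich, J., Israel, R., Lieb, E. H. and Simon, B. (1978). Phase transitions and reflection positivity I. *Comm. Math. Phys.*

Hsu, D., Kakade, S. M. and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. *J. Comput. Syst. Sci.*

Huang, Q., Ge, R., Kakade, S. M. and Dahleh, M. (2016). Minimal realization problems for hidden Markov models. *IEEE Trans. Signal Process.*

Kakade, S. M., Krishnamurthy, A., Mahajan, G. and Zhang, C. (2023). Learning hidden Markov models using conditional samples. *COLT*.

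Li, K.-C. (1991). Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.*

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.

Liu, A. and Moitra, A. (2025). Model stealing for any low-rank language model. *STOC*.

Loyal, J. D., Zhu, R., Cui, Y. and Zhang, X. (2021). Dimension reduction forests: local variable importance using structured random forests. arXiv:2103.13233.

Mossel, E. and Roch, S. (2006). Learning nonsingular phylogenies and hidden Markov models. *Ann. Appl. Probab.*

Noé, F. and Nüske, F. (2013). A variational approach to modeling slow processes in stochastic dynamical systems. *Multiscale Model. Simul.*

Noé, F., Wu, H., Prinz, J.-H. and Plattner, N. (2013). Projected and hidden Markov models for calculating kinetics and metastable states of complex molecules. *J. Chem. Phys.*

Rabani, Y., Schulman, L. J. and Swamy, C. (2014). Learning mixtures of arbitrary distributions over large discrete domains. *ITCS*.

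Sharan, V., Kakade, S. M., Liang, P. and Valiant, G. (2017). Learning overcomplete HMMs. *NeurIPS*.

Sharan, V., Kakade, S. M., Liang, P. and Valiant, G. (2018). Prediction with a short memory. *STOC*.

Zhou, F. (2026). Linear regression with self-selection bias in polynomial time. arXiv:2611.17228.

# Supplementary Material

## S.1 Overview of Two Standard Tools

**Lemma S.1.** *If a random vector has Euclidean norm at most $b$, then the average of $O((b/\xi)^2\log(2/\beta))$ independent copies is within $\xi\le b$ of its mean with probability at least $1-\beta$.*

*Proof.* With $N$ copies, the expected deviation is at most $b/\sqrt N$. Changing one copy changes the deviation by at most $2b/N$. Apply the bounded differences inequality. ∎

We apply this lemma to matrices through the Frobenius norm.

**Lemma S.2.** *Let $p$ be a law on $\Sigma^L$, and let $\tilde p$ be a real function with $\sum_x|\tilde p(x)-p(x)|\le\alpha$. Then (3.2) gives $d_{\rm TV}(\hat p,p)\le L\alpha$.*

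*Proof.* For nonnegative vectors $x$ and $y\neq0$, the triangle inequality gives
$$\Big\|x-\frac{\|x\|_1}{\|y\|_1}\,y\Big\|_1\le2\|x-y\|_1.\tag{S.1}$$
If $y=0$, the same bound holds with any probability vector in place of $y/\|y\|_1$.

Apply this with $x_c=p(uc)$ and $y_c=\tilde p(uc)_+$, and sum over prefixes $u$ of a fixed length. Taking marginals and positive parts does not increase the distance to $p$. Therefore
$$\sum_up(u)\,\|\hat p(\cdot\mid u)-p(\cdot\mid u)\|_1\le2\alpha .$$
Replacing the $L$ conditional laws one at a time yields $\|\hat p-p\|_1\le2L\alpha$. ∎

## S.2 Computational Complexity Analysis

**Evaluation.** By induction, the decoder returned at $(s,t]$ has the form
$$F(c_{s+1}\cdots c_t)=A_t(c_t)\cdots A_{s+1}(c_{s+1}),$$
where each matrix has at most $k$ rows and columns. Indeed, composition concatenates two such products, and Algorithm 2 only multiplies the rightmost factor by a fixed matrix.

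The statistic returned at $(s,t]$ is computed from $D(v)$ and one evaluation of the node's input $\chi$. That input is either the constant $1$ or a statistic returned by a node with left endpoint $t$. An evaluation therefore passes through disjoint intervals and costs $T\,\mathrm{poly}(k,n)$ operations. The same bound holds for $z$ and $\phi_y$.

Prefix sums of (3.1) are obtained by replacing the matrix at each unspecified position with its sum over symbols. Thus (3.2) can be evaluated and sampled in time $\mathrm{poly}(k,n,L)$.

**Sample size.** The tree has $2T-1$ nodes, and every node has $\eta\ge\eta_0:=\delta_0/(35k)$. We abort a run that exceeds the replacement bound of Theorem 4.2. The total number of averages is then
$$K=O\big(Tk^2\log(11B/\eta_0)\big).$$
The summands of $\hat C$ have Frobenius norm at most $1$, and those of $\hat M_y$ have norm at most $\theta^{-1/2}$. By Lemma S.1,
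$$O\big(k^2B^6\eta_0^{-6}\log(2K/\beta)\big)$$
twin samples per average make each one accurate with conditional probability at least $1-\beta/K$. The samples are fresh, so this applies although the functions being averaged depend on earlier data. Hence all runs are accurate with probability at least $1-\beta$.

Since $k\ge2$, we have $T\le k^J$ and $\eta_0^{-1}\le35k^{9J+1}/\delta$. The total cost is therefore $\mathrm{poly}(n,1/\delta)\,k^{O(\log2T)}\log(2/\beta)$.

## S.3 Proofs of Theorems 4.1–4.4

**Proof of Theorem 4.1.** For (a), condition on $S_t$ and use the independence of $Y$ and $Y'$. The vector $\bar f$ is a linear image of the conditional law of $X_{t+1:T}$. By Assumption 2, its values span at most $k$ dimensions, which bounds the rank.

For (b), write $\mu$, $\mu_1$ and $\mu_2$ for the targets on $(s,t]$, $(u,t]$ and $(s,u]$, respectively. Let $I_v=\mathbb 1\{X_{s+1:u}=v\}$. Assumption 1 and the tower property give
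$$\mu(vv')=\mathbb E[I_v\,\mu_1(v')\mid S_s],\qquad \mu_2(v)=\mathbb E[I_v\,\bar\psi_1\mid S_s].$$
Consequently,
$$\mu(vv')-F_1(v')F_2(v)\bar\psi_2=\mathbb E\big[I_v\{\mu_1(v')-F_1(v')\bar\psi_1\}\mid S_s\big]+F_1(v')\{\mu_2(v)-F_2(v)\bar\psi_2\}.$$
Take norms and sum over $v$ and $v'$. Since $\sum_vI_v=1$, the result is at most
$$\mathbb E\Big[\sum_{v'}|\mu_1(v')-F_1(v')\bar\psi_1|\ \Big|\ S_s\Big]+g_1\sum_v|\mu_2(v)-F_2(v)\bar\psi_2| .$$
Conditional expectation is a contraction in $L^2$, so the error is at most $\eta_1+g_1\eta_2$. Finally,
$$\sum_{v,v'}|F_1(v')F_2(v)y|\le g_1\sum_v|F_2(v)y|\le g_1g_2|y|,$$
which bounds the gain. ∎

**Proof of Theorem 4.2.** We follow the steps of Algorithm 2.

*The inverse regression step.* Let $C=\mathbb E[\bar\psi\bar\psi^{\rm T}]$. By Theorem 4.1(a), $C$ is the expectation of $\hat C$, and it is positive semidefinite with rank at most $k$. Accuracy gives $\|\hat C-C\|\le\theta\eta/B\le\theta$. By Weyl's inequality, $d\le k$. Since $|\psi|\le1$, we have $\|\hat C\|\le1$, so $D$ has gain at most $B$.

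Put $Q=I-UU^{\rm T}$. The matrix $QCQ$ has rank at most $k$ and eigenvalues at most $2\theta$. Thus $\|Q\bar\psi\|_2^2\le2k\theta=\eta^2/B^2$. Because $F(v)\bar\psi-D(v)\bar z=F(v)Q\bar\psi$, the random variable
$$\Delta=\sum_v|\mu_\chi(v)-D(v)\bar z|\qquad\text{satisfies}\qquad\|\Delta\|_2\le2\eta.\tag{S.2}$$
If $d=0$, this proves the theorem. Otherwise, let $R=\mathbb E[\bar z\bar z^{\rm T}]$. Then
$$R-I=\Lambda^{-1/2}U^{\rm T}(C-\hat C)U\Lambda^{-1/2},$$
so that
$$\|R-I\|\le\eta/B,\qquad\|R\|\le2.\tag{S.3}$$

*The tests.* For $y\ne0$, define $M_y=\sum_vD(v)^{\rm T}G_y(v)$. Since $|G_y|\le1$ and $D$ has gain at most $B$,
$$M_y^{\rm T}y=\|Dy\|_1,\qquad|M_y|\le B.$$
Also $|\phi_y|\le1$, and
$$\bar\phi_y=\sum_vG_y(v)^{\rm T}\mu_\chi(v)=M_y^{\rm T}\bar z+\rho_y,\qquad|\rho_y|\le\Delta .$$
By Theorem 4.1(a), the expectation of $\hat M_y$ is
$$\mathbb E[\bar\phi_y\bar z]=RM_y+\mathbb E[\rho_y\bar z].$$
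By (S.3), $|RM_y-M_y|\le\eta$. For each unit vector $w$, Cauchy–Schwarz with (S.2) and (S.3) gives
$$\big|\mathbb E[\rho_y\,w^{\rm T}\bar z]\big|\le2\sqrt2\,\eta\le3\eta .$$
Adding the sampling error, we obtain $|\hat M_y-M_y|\le5\eta$. The definition of $a(y)$ now yields
$$a(y)^{\rm T}y\ge\|Dy\|_1,\qquad|a(y)-M_y|\le10\eta.\tag{S.4}$$
In particular, $|a(y)|\le11B$ and
$$\|\bar\phi_y-a(y)^{\rm T}\bar z\|_2\le2\eta+10\sqrt2\,\eta\le17\eta .$$
The initial pairs $(\eta\mathbf e_i,0)$ obey the same two bounds. Hence, throughout the run,
$$|a_i|\le11B,\qquad|f_i|\le1,\qquad\|\bar f_i-a_i^{\rm T}\bar z\|_2\le17\eta.\tag{S.5}$$

*Termination.* Replacing $a_i$ by $a(y_i)$ multiplies $\det[a_1,\dots,a_d]$ by $a(y_i)^{\rm T}y_i>2$. In particular, the vectors $a_i$ remain a basis. The determinant starts at $\eta^d$ and never exceeds $(11B)^d$, by Hadamard's inequality. There are therefore at most $d\log_2(11B/\eta)$ replacements. At termination, (S.4) gives $\|Dy_i\|_1\le2$ for every $i$.

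*The output.* By (S.5), $|\psi'|\le1$. For $|w|\le1$,
$$\|F'w\|_1\le2\sqrt d\,\sum_i|w_i|\le2d\le2k .$$
Since the two bases are dual, $\bar z=\sum_iy_i\,(a_i^{\rm T}\bar z)$. Therefore
$$D(v)\bar z-F'(v)\bar\psi'=\sum_{i=1}^dD(v)y_i\,\big(a_i^{\rm T}\bar z-\bar f_i\big).$$
Sum the norms over $v$ and take the $L^2$ norm. By (S.5), the result is at most $34d\eta$. Together with (S.2), the error is at most $2\eta+34k\eta\le35k\eta$. ∎

**Proof of Theorem 4.3.** By Section S.2, we may assume that all runs are accurate. We claim that a node with $j=\lceil\log_2(t-s)\rceil$ returns a reduction with dimension at most $k$, gain at most $2k$, and error at most $\delta_j$, whatever its input statistic.

At a leaf, step 1 of Algor 1 has $F(c)\bar\psi=\mu_\chi(c)$. Its error is zero and its gain is at most $\sqrt n\le B$, so Theorem 4.2 proves the claim.

At an internal node, both children have length at most $2^{j-1}$. By induction and Theorem 4.1(b), their composition has gain at most $4k^2\le B$ and error at most
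$$(1+2k)\,\delta_{j-1}\le\frac{2.5k\,\delta_j}{100k^2}\le\frac{\delta_j}{35k}=\eta .$$
Theorem 4.2 again proves the claim. At the root, $\delta_J=\delta$. The cost was bounded in Section S.2. ∎

**Proof of Theorem 4.4.** Since $L\ge2T+1$, each window supplies a twin sample at any required time. Apply Theorem 4.3 with $S_t=H_t$ and failure probability $\beta/2$, and condition on its success.

Let $p_h$ be the law of $X_{1:T}$ given $H_0=h$. Write $\bar\psi(h)$ for the mean of $\psi$ under $p_h$, and put
$$q_h(v)=F(v)\bar\psi(h),\qquad r(h)=\sum_v|q_h(v)-p_h(v)| .$$
Then $\sum_h\pi_hr(h)^2\le\delta^2$.

Let $H=H_{T+1}$ and $H'=H_{T+\ell}$, each of which has law $\pi$. By the Markov property and reversibility, given $(H,H',Z)$ the words $V$ and $V'$ are independent with laws $p_H$ and $p_{H'}$. With $N_c=\mathbb E[\mathbb 1\{Z=c\}\psi(V)\psi(V')^{\rm T}]$, it follows that
$$p(v,c,v')=\mathbb E\big[\mathbb 1\{Z=c\}\,p_H(v)\,p_{H'}(v')\big],$$
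$$F(v)N_cF(v')^{\rm T}=\mathbb E\big[\mathbb 1\{Z=c\}\,q_H(v)\,q_{H'}(v')\big].$$
The $\ell_1$ distance between these two functions is at most
$$\mathbb E\big[r(H)+r(H')+r(H)r(H')\big]\le2\delta+\delta^2\le3\delta .$$

It remains to replace $N_c$ by $\hat N_c$. For a matrix $E$ with at most $k$ rows and columns, its singular value decomposition and the gain bound give
$$\sum_{v,v'}|F(v)EF(v')^{\rm T}|\le4k^{5/2}\|E\|_F .$$
There are at most $n^2$ values of $c$, so the additional error is at most
$$4k^{5/2}n\Big(\sum_c\|\hat N_c-N_c\|_F^2\Big)^{1/2}.$$
The array being averaged has Euclidean norm at most $1$. By Lemma S.1, $\mathrm{poly}(k,n,1/\delta)\log(2/\beta)$ windows make this term at most $\delta$ with probability at least $1-\beta/2$.

Thus $\|\tilde p-p\|_1\le4\delta$, and Lemma S.2 gives $d_{\rm TV}(\hat p,p)\le4L\delta=\varepsilon$. The cost bounds follow from Section S.2 and $L\le k^{\log_2L}$. ∎

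## S.4 Proofs of Corollaries 5.1–5.3

**Proof of Corollary 5.1.** We first recall the short-memory argument of Sharan et al. (2018). Consider the conditional mutual informations
$$\iota_j=I(X_0;X_{-\infty:-j-1}\mid X_{-j:-1}),\qquad j\ge0 .$$
They are nonincreasing in $j$, because conditioning reduces entropy. By stationarity, the chain rule, and data processing through $H_0$,
$$\sum_{j=0}^{L-1}\iota_j=I(X_{0:L-1};X_{-\infty:-1})\le\log k .$$
Hence $\iota_{L-1}\le(\log k)/L$. By Pinsker's inequality, the true predictor based on $L-1$ symbols is within $\sqrt{(\log k)/(2L)}\le\varepsilon/2$ of the infinite-past predictor on average.

Now apply Theorem 4.4 with accuracy $\varepsilon/4$. By (S.1),
$$\sum_{u\in\Sigma^{L-1}}p(u)\,d_{\rm TV}\big(\hat p(\cdot\mid u),p(\cdot\mid u)\big)\le\|\hat p-p\|_1\le\varepsilon/2 .$$
The triangle inequality completes the proof. ∎

**Proof of Corollary 5.2.** Let $1=\lambda_1,\lambda_2,\dots$ be the eigenvalues of $P$. Reversibility and Cauchy–Schwarz give
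$$\sum_h\pi_h\,d_{\rm TV}\big(P^g(h,\cdot),\pi\big)\le\frac12\Big(\sum_{i\ge2}\lambda_i^{2g}\Big)^{1/2}\le\sqrt k\,e^{-\gamma g}.$$
By the Markov property, $N$ windows separated by $g$ steps are therefore within total variation $N\sqrt k\,e^{-\gamma g}$ of $N$ independent windows. Take $N$ from Theorem 4.4 with $\beta=0.05$, and take $g=\lceil\gamma^{-1}\log(20Nk)\rceil$. ∎

**Proof of Corollary 5.3.** Set $S_t=X_{1:t}$. Assumption 1 is immediate, Assumption 2 is the rank condition, and the two completions form a twin sample. Apply Theorem 4.3 with $\delta=\varepsilon/(2T)$ and $\beta=0.05$.

Since $S_0$ is constant, $\bar\psi=\mathbb E\psi$. By Lemma S.1, with probability at least $0.95$ a fresh average $\hat m$ is within $\delta/(2k)$ of this mean. The function $\tilde p(v)=F(v)\hat m$ then satisfies $\|\tilde p-p\|_1\le2\delta$. Lemma S.2 gives total variation error at most $2T\delta=\varepsilon$. ∎
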